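\documentclass[12pt, a4paper]{amsproc}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\SL{{\rm SL}}\def\SU{{\rm SU}}\def\Sp{{\rm Sp}}\def\Sz{{\rm Sz}}
\def\PSL{{\rm PSL}}\def\PGL{{\rm PGL}}\def\PSU{{\rm PSU}}\def\PSp{{\rm PSp}}
\def\POm{{\rm P}\Omega}\def\GF{{\rm GF}}\def\Aut{{\rm Aut}}
\def\Q{\mathcal{Q}}\def\eps{\varepsilon}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\title[Point transitive generalized quadrangles]{On generalized quadrangles of even order with a point transitive group of automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ghinelli conjectured, and Feng proved, that no group of automorphisms acts regularly on the points of a generalized quadrangle of order $(s,s)$ with $s$ even. We settle the corresponding question for arbitrary transitive groups: if such a quadrangle has a group of automorphisms that is transitive on points, then $s$ is a power of $2$ and the quadrangle is the symplectic quadrangle $W(s)$. Nothing is assumed about primitivity, the action on lines, or the point stabilizer. In particular, Kantor's conjecture on flag transitive quadrangles holds for these orders.
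\end{abstract}

\maketitle

\section{Introduction}

A \textit{finite generalized quadrangle} of \textit{order} $(s,t)$ is a geometry of points and lines, with $s+1$ points on each line and $t+1$ lines through each point, whose incidence graph has diameter $4$ and girth $8$. It is \textit{thick} if $s,t\ge2$, and it has \textit{order} $s$ if $s=t$. The standard example of order $s$ is the symplectic quadrangle $W(s)$, formed by the totally isotropic subspaces of a $4$-dimensional symplectic space over $\GF(s)$. There are also nonclassical examples of every order $2^k\ge 8$, and it is not known whether the order must be a prime power. We refer to \cite{fgq} for these examples and for the general theory.

A natural way to search for new quadrangles is to prescribe a group that is transitive on points. For even order, attention has centered on \textit{regular} groups, those with trivial point stabilizer. Ghinelli \cite{ghinelli} conjectured that a quadrangle of even order has no point regular group, and Yoshiara \cite{yoshiara} extended her methods to other orders. Swartz \cite{swartz} studied groups that are regular on both points and lines, showed that they require $s$ to be even and greater than $10^8$ when $s>1$, and conjectured that they do not exist. Both conjectures were proved by Feng \cite{feng}. The groups in question have odd order, and their solvability is the starting point of these arguments.

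Once point stabilizers are allowed, the known classification theorems need much more than transitivity on points. They assume distance transitivity \cite{BVM}, transitivity on antiflags or local $2$-transitivity \cite{BLS1,BLS2}, or, in recent work of Burness, Feng and Lu \cite{BFL}, transitivity on flags together with primitivity on both points and lines. These are all cases of Kantor's conjecture \cite{kantor91} that, up to duality, there are only two nonclassical flag transitive quadrangles. Afton and Swartz \cite{AS} ruled out point transitive groups for certain special parameters.

Our main result classifies the quadrangles of even order under point transitivity alone.

\begin{thm}\label{thm:main}
Let $\Q$ be a finite generalized quadrangle of even order $s\ge2$, and let $G$ be a group of automorphisms of $\Q$ that is transitive on points. Then $s$ is a power of $2$ and $\Q\cong W(s)$. If $s>4$, then $G$ is almost simple with socle $\Sp_4(s)$ or $\SL_2(s^2)$.
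\end{thm}

Both groups are indeed transitive on the points of $W(s)$. Since $W(s)$ is self-dual for even $s$, the same quadrangles are obtained from transitivity on lines. We record two immediate consequences.

\begin{cor}
Kantor's conjecture holds for all generalized quadrangles of even order $s$.
\end{cor}

\begin{cor}
Let $k\ge3$ be odd. A $k$-regular graph of girth $8$ that attains the Moore bound and is vertex transitive or edge transitive is the incidence graph of $W(k-1)$.
\end{cor}

The main new tool is Proposition \ref{prop:key}, which concerns automorphisms of $p$-power order, where $p$ divides the number of points. For these, the trace congruence of Benson \cite{benson} can be replaced by an exact formula, by means of the Brauer quotient of a permutation module \cite{broue}. It follows that they fix at most $2s$ points, whereas the general bound (see \cite{BPP}) is quadratic in $s$. The formula also separates the primes dividing $s+1$ from those dividing $s^2+1$. For regular groups, Feng \cite{feng} observed such a separation for linear characters, and weaker bounds on conjugacy classes of the kind we obtain are used throughout \cite{ghinelli,yoshiara,swartz}.

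The proof depends on the classification of finite simple groups. Following Kantor's approach to projective planes \cite{kantor87}, it uses the list of maximal subgroups of odd index. We also borrow the treatment of root subgroups in \cite{LaSe}, and Serre's argument for groups acting on trees \cite{serre}. We do not settle the case of odd order, for which we expect the following.

\begin{conj}\label{conj:odd}
A thick generalized quadrangle of odd order $s$ with a point transitive group of automorphisms is $W(s)$ or its dual.
\end{conj}

Section \ref{sect:background} collects background material, and Section \ref{sect:key} contains the exact formula. In Section \ref{sect:reduction} we show that $G$ is almost simple of Lie type. Sections \ref{sect:coprime} and \ref{sect:divides} treat, respectively, the cases in which the characteristic does not and does divide the number of points.

\section{Background}\label{sect:background}

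\subsection{Group theory}

For a positive integer $k$ and a prime or set of primes $\pi$, we write $k_\pi$ for the $\pi$-part of $k$. The subgroup generated by the $2$-elements of a group $Y$ is $O^{2'}(Y)$.

\begin{lem}\cite{broue}\label{lem:brauer}
Let $g$ be a permutation of $p$-power order of a finite set, and let $E$ be an idempotent matrix over the $p$-adic integers that commutes with $g$. The trace of $g$ on the image of $E$ equals the rank modulo $p$ of the principal submatrix of $E$ indexed by the fixed points of $g$.
\end{lem}

Indeed, the image of $E$ is a summand of a permutation module for a $p$-group, so it has a basis permuted by $g$. Both numbers are then the dimension of its Brauer quotient.

Now let $T$ be a simple group of Lie type over $\GF(q)$, where $q=r^e$ and $r$ is prime. We regard $\Sp_4(2)'$, $G_2(2)'$ and ${}^2G_2(3)'$ as $A_6$, $\PSU_3(3)$ and $\SL_2(8)$, and we count ${}^2F_4(2)'$ as sporadic. We write $\PSL^+=\PSL$ and $\PSL^-=\PSU$, and \textit{rank} means the rank of the BN-pair. Let $U$ be a Sylow $r$-subgroup of $T$. Every proper subgroup containing $U$ lies in a proper parabolic subgroup; see \cite{GLS} for this and other standard facts.

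Let $Z\le Z(U)$ be the center of the root subgroup of the highest root, so $|Z|=q$. The conjugates of the nonidentity elements of $Z$ are the \textit{long root elements}. Let $1\ne z\in Z$, and put
\[\zeta=|z^T|,\qquad \beta=\zeta/|z^T\cap U|.\]
Table \ref{tab:root} gives $\zeta$ and, for most $T$, defines a power $M$ of $r$.

\begin{table}[ht]
\small
\[\begin{array}{lll}
T&\zeta&M\\ \hline
\PSL_n^\eps(q),\ n\ge3&(q^n-\eps^n)(q^{n-1}-\eps^{n-1})/(q-\eps)&q^{n-1}\\
\Sp_{2n}(q),\ q\text{ even},\ n\ge2&q^{2n}-1&q^n/2\\
\PSp_{2n}(q),\ q\text{ odd},\ n\ge1&(q^{2n}-1)/2&\text{undefined}\\
\Omega_{2n+1}(q),\ q\text{ odd},\ n\ge3&(q^{2n}-1)(q^{2n-2}-1)/(q^2-1)&q^{2n-2}\\
\POm_{2n}^\eps(q),\ n\ge4&(q^n-\eps)(q^{n-2}+\eps)(q^{2n-2}-1)/(q^2-1)&q^{2n-3}\\
G_2(q)&q^6-1&q^3\text{ if }r\ne3\\
{}^2G_2(q)&(q^3+1)(q-1)&\text{undefined}\\
{}^3D_4(q)&(q^2-1)(q^8+q^4+1)&q^5\\
F_4(q)&(q^4+1)(q^{12}-1)&q^8/\gcd(2,q)\\
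{}^2F_4(q)&(q^2-1)(q^3+1)(q^6+1)&q^5\\
E_6^\eps(q)&(q^4+1)(q^{12}-1)(q^6+\eps q^3+1)&q^{11}\\
E_7(q)&(q^6+1)(q^{14}-1)(q^{18}-1)/(q^4-1)&q^{17}\\
E_8(q)&(q^6+1)(q^{10}+1)(q^{12}+1)(q^{30}-1)&q^{29}
\end{array}\]
\caption{Long root elements}\label{tab:root}
\end{table}

\begin{lem}\label{lem:root}
Suppose that $M$ is defined.
\begin{itemize}
\item[(i)] $M$ divides $\chi(1)-\chi(z)$ for every character $\chi$ of $T$.
\item[(ii)] If $q$ is odd, then $8$ divides $\zeta$, and $\zeta<M^2q/(q-1)$.
\item[(iii)] If $q$ is even, $T$ has rank at least $2$, and $M\ge16$, then $\beta\le M^{3/2}$.
\item[(iv)] If $q$ is odd and $T$ is $E_6(q)$ or $\PSL_n(q)\not\cong\PSL_3(3)$, then $\beta<M$.
\end{itemize}
\end{lem}

\begin{proof}
Call $T$ \textit{generic} unless $q$ is even and $T$ is $\Sp_{2n}(q)$, $F_4(q)$ or ${}^2F_4(q)$. Table \ref{tab:root} gives (ii), and shows that its inequality holds for all generic $T$.

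Let $R=O_r(N_T(Z))$. The nonidentity elements of $Z$ are conjugate, so $\chi(1)-\chi(z)=qk$, where $k$ is the multiplicity in $\chi|_Z$ of any nontrivial linear character $\lambda$. We use the structure of $R$ as in \cite{LaSe}. If $T$ is generic, then $R$ is special of order $M^2/q$, and its irreducible characters over $\lambda$ have degree $M/q$. For $\Sp_{2n}(q)$ and $F_4(q)$ with $q$ even, $Z(R)$ is the $(2j+1)$-dimensional orthogonal module for $\Sp_{2j}(q)$, with $j=n-1$ and $j=3$ respectively. The extensions of $\lambda$ to $Z(R)$ form orbits of lengths $q^j(q^j\pm1)/2$, and the irreducible characters of $R$ over them have degree $1$ and $q^4$ respectively. For ${}^2F_4(q)$, the second center of $R$ is abelian of order $q^5$, and $R$ is transitive on the $q^4$ extensions of $\lambda$ to it. In each case $M/q$ divides $k$, proving (i).

By the Bruhat decomposition, a simple root subgroup conjugate to $Z$ has $(|R|/q)^{1/2}$ conjugates under $U$. If $T$ is generic and has $l\ge1$ such simple root subgroups, then $|z^T\cap U|\ge l(q-1)M/q$, so
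\[\beta<\frac Ml\Big(\frac q{q-1}\Big)^2\le4M.\]
This gives (iv). The same count gives $\beta<5M$ for $F_4(q)$ with $q$ even. In the other cases of rank at least $2$, a direct count gives $\beta=q^n+1$ for $\Sp_{2n}(q)$ and for $\PSU_n(q)$ with $n$ odd, and $\beta=q^6+1$ for ${}^2F_4(q)$. Now (iii) follows.
\end{proof}

\begin{lem}\cite{kantor87,LiSa,maslova}\label{lem:odd}
Let $q$ be odd and $T\ne\PSL_2(q)$. Up to conjugacy in $\Aut(T)$, a maximal subgroup $K$ of odd index in $T$ is among the following.
\begin{itemize}
\item[(i)] The normalizer of a subfield subgroup over $\GF(q_0)$, where $q=q_0^k$ with $k$ an odd prime.
\item[(ii)] For classical $T$, the stabilizer of a subspace, or of a decomposition into subspaces of equal dimension. Unless $T=\PSL_n(q)$, the subspaces are nondegenerate, and the summands are orthogonal and isometric.
\item[(iii)] $M_{10}$ in $\PSU_3(5)$; $\PSp_4(q).2$ in $\PSL_4^\pm(q)$; and, for $q$ prime, $2^4.A_5$ in $\PSp_4(q)$, $2^4.A_6$ in $\PSL_4^\pm(q)$, $\Omega_7(2)$ in $\Omega_7(q)$, and $\Omega_8^+(2)$ in $\POm_8^+(q)$.
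\item[(iv)] For exceptional $T$, the normalizer of a maximal torus, or of a subsystem subgroup of type $A_1\tilde A_1$ or $A_2^\pm$ in $G_2$; $A_1(q)A_1(q^3)$ or $A_2^\pm$ in ${}^3D_4$; $B_4$ or $D_4$ in $F_4$; $D_4$ or $D_5^\pm$ in $E_6^\pm$; $A_1D_6$, $A_1^3D_4$ or $A_1^7$ in $E_7$; $D_8$, $D_4^2$ or $A_1^8$ in $E_8$.
\item[(v)] A parabolic subgroup of type $D_5$ in $E_6(q)$; $G_2(q)$ in ${}^3D_4(q)$; $G_2(2)$ or $2^3.\SL_3(2)$ in $G_2(q)$ with $q$ prime; $2\times\PSL_2(q)$ or $(2^2\times D_{(q+1)/2}){:}3$ in ${}^2G_2(q)$.
\end{itemize}
If $T$ is orthogonal in (ii) and $q\equiv1\pmod4$, then the Witt indices of the summands (or of the subspace and its complement) add up to that of the whole space, except for decompositions into $1$-spaces.
\end{lem}

The last assertion can be checked directly: for $q\equiv 1\pmod 4$, the full orthogonal group of dimension $d$ and Witt index $w$ has order with $2$-part $2^{d-w}\big((q-1)^w\,w!\big)_2$.

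\subsection{Generalized quadrangles}

\begin{lem}\cite[1.2.1--1.2.3, 2.2.1, 5.2.3, 6.3]{fgq}\label{lem:basics}
Let $\Q$ be a thick generalized quadrangle of order $(s,t)$.
\begin{itemize}
\item[(i)] $\Q$ has $(s+1)(st+1)$ points and $(t+1)(st+1)$ lines, $s\le t^2$, and $t\le s^2$.
\item[(ii)] Let $B$ be the $0$--$1$ matrix of the relation ``equal or collinear'' on points, and let $J$ be the all-ones matrix. The eigenvalues of $B$ are $st+s+1$ (once), $s$ and $-t$. The projections onto the last two eigenspaces are
\[E^+=\frac1{s+t}\Big(B+tI-\frac{t+1}{st+1}J\Big),\qquad E^-=\frac1{s+t}\Big(sI-B+\frac1{s+1}J\Big),\]
and $E^-$ has rank $s^2(st+1)/(s+t)$.
\item[(iii)] If $s=t$, then a proper subquadrangle of order $(s',t')$ has $s't'\le s$.
\item[(iv)] If $s=t\in\{2,4\}$, then $\Q\cong W(s)$.
\end{itemize}
\end{lem}

In view of (iv), for the rest of the paper $\Q$ has even order $s\ge6$. It has
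\[v=(s+1)(s^2+1)\]
points and $v$ lines. Let $\sigma$ and $\tau$ be the sets of primes dividing $s+1$ and $s^2+1$, respectively. These are disjoint sets of odd primes, and each prime in $\tau$ is congruent to $1$ modulo $4$.

Let $\Gamma$ be the incidence graph of $\Q$, so a \textit{vertex} is a point or a line and a \textit{flag} is an edge. For an automorphism or group of automorphisms $K$, let $\Gamma_K$ be the subgraph induced on the fixed vertices, and let $f(K)$ and $b(K)$ be the numbers of fixed points and fixed lines. If $\Gamma_K$ contains a cycle, then it is a grid, a dual grid or a thick subquadrangle \cite[Section 2.4]{fgq}.

\begin{lem}\label{lem:fixed}
\begin{itemize}
\item[(i)] If a thick proper subquadrangle of order $(s',t')$ has $f$ points, then $v/f>s$ and
\[v/f\ge(s^2+1)/(s'+1)\ge s^{4/3}-s^{2/3}+1.\]
\item[(ii)] Let $V\ne1$ be a $p$-group of automorphisms, where $p$ divides $s$. Then $\Gamma_V$ is a thick proper subquadrangle or a nonempty tree of diameter at most $4$. In both cases $v/f(V)>s$.
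\item[(iii)] Every orbit on vertices of a point transitive group has length divisible by $s^2+1$.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma \ref{lem:basics}, $s't'\le s$, $s'\le s/2$ and $s'\le s^{2/3}$, which gives (i).

In (ii), $V$ fixes a point, and each fixed vertex has $1\pmod p$ fixed neighbors. Two fixed vertices are joined by $1$ or $s+1$ shortest paths, and one of these is fixed. So $\Gamma_V$ is connected of diameter at most $4$, and has no vertex of valency $2$. This gives the two alternatives. A tree of this kind has at most $s^2+s+1<v/s$ points.

For (iii), an orbit of lines covers every point equally often.
\end{proof}

A group that stabilizes a subtree of $\Gamma$ stabilizes its central vertex or edge, and hence fixes a vertex of it. We use this without further comment.

\section{Automorphisms of $p$-power order, where $p$ divides the number of points}\label{sect:key}

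For an automorphism $g$, let $X(g)$ be the set of points $x$ that are equal or collinear to $x^g$. Let $\chi^\pm$ be the characters of $\Aut(\Q)$ on the images of $E^\pm$, and put $\theta=\chi^+-\chi^-$. Then $\theta(1)=s^2$, and the traces of $g$ and $Bg$ are
\begin{equation}\label{eq:trace}
f(g)=1+\chi^+(g)+\chi^-(g),\qquad |X(g)|=s^2+s+1+s\,\theta(g).
\end{equation}

\begin{prop}\label{prop:key}
Let $g\ne1$ be an automorphism of $p$-power order, where $p$ divides $v$. Write $f=f(g)$ and $b=b(g)$.
\begin{itemize}
\item[(i)] If $g$ fixes a flag, then $\Gamma_g$ is a thick subquadrangle whose order $(s',t')$ satisfies $s'\equiv t'\equiv s\pmod p$. With $c=s't'$, we have
\[f<2s,\qquad b<2s,\qquad |f-b|<s,\qquad s>(c+1)(\sqrt c-1).\]
If $s'=t'$, then $\theta(g)=s'^2$.
\item[(ii)] If $g$ fixes no flag and $p\in\tau$, then $f=b=0$ and $|X(g)|=s^2+1$.
\item[(iii)] If $g$ fixes no flag and $p\in\sigma$, then $fb=0$, both $f$ and $b$ are at most $s+1$, and $|X(g)|=(s+1)^2-sf$.
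\end{itemize}
\end{prop}

\begin{proof}
The matrix $E^-$ is $p$-integral if $p\in\tau$, and $E^+$ is $p$-integral if $p\in\sigma$, so Lemma \ref{lem:brauer} applies to one of them. Each fixed vertex has $s+1\pmod p$ fixed neighbors. Also, an automorphism that fixes a point and a line fixes the shortest path between them, and so fixes a flag.

If $p\in\tau$, then $s+1\not\equiv0,1,2\pmod p$. So in (ii) there are no fixed vertices, and $\chi^-(g)=0$. Now \eqref{eq:trace} gives $\theta(g)=-1$ and $|X(g)|=s^2+1$.

In (iii), the fixed points are pairwise noncollinear, so the submatrix of $E^+$ that they index vanishes modulo $p$. Hence $\chi^+(g)=0$, and $|X(g)|=(s+1)^2-sf$. Since $|X(g)|\ge f$, we get $f\le s+1$, and dually $b\le s+1$.

In (i), each fixed vertex has a fixed neighbor, and hence at least three. So $\Gamma_g$ is a thick subquadrangle with $s'\equiv t'\equiv s\pmod p$. By Lemma \ref{lem:basics} (ii), the relevant submatrix of $E^+$ or $E^-$ is congruent modulo $p$ to the corresponding projection for $\Gamma_g$. Thus one of $\chi^\pm(g)$ is the rank of that projection, and by \eqref{eq:trace} the same is true of the other. So
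\[\theta(g)=f-1-\frac{2s'^2(c+1)}{s'+t'},\qquad f=(s'+1)(c+1),\qquad b=(t'+1)(c+1).\]
If $s'=t'$, this gives $\theta(g)=s'^2$. The set $X(g)$ contains all $f+b(s-s')$ points that lie on fixed lines. Put $w=(s'^2+t'^2)/(s'+t')$. Substituting in \eqref{eq:trace}, we find
\begin{equation}\label{eq:key}
0\le|X(g)|-f-b(s-s')=s^2+c^2-s(c+1)w.
\end{equation}
Since $c\le s$, it follows that $s>(c+1)(w-1)$. Now $w\ge\sqrt c$, and
\[w-|s'-t'|=2\min(s',t')^2/(s'+t')\ge1\]
by Lemma \ref{lem:basics} (i). Hence $s>(c+1)(\sqrt c-1)$ and $s>|f-b|$.

By duality, it remains to prove $f<2s$. If $s'=t'=2$, then $f=15$, and \eqref{eq:key} gives $s\ge8$. Otherwise $w\ge\max(13/5,\,4s'/5)$. Suppose that $s\le f/2$. The function $x+c^2/x$ increases for $x\ge c$, so \eqref{eq:key} gives $(c+1)w\le f/2+2c^2/f$, and so
\[w<\frac{s'+1}2+\frac2{s'+1}.\]
The right side is at most $5/2$ if $s'\le3$, and at most $4s'/5$ if $s'\ge4$, a contradiction.
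\end{proof}

We call $g$ \textit{$\tau$-free} in case (ii) and \textit{$\sigma$-free} in case (iii). In all three cases, $g$ fixes fewer than $2s$ points and fewer than $2s$ lines.

\begin{lem}\label{lem:classes}
Let $G$ be point transitive, and let $N$ be a normal subgroup whose orbits on points have length $\nu$. Let $g\in G$ be as in Proposition \ref{prop:key}.
\begin{itemize}
\item[(i)] If $g$ is $\tau$-free and $p_1\in\sigma$, then every $p_1$-subgroup of $C_G(g)$ fixes a point. If also $g\in N$, then $\nu_\sigma$ divides $|g^N|$.
\item[(ii)] The same holds with $\sigma$ and $\tau$ interchanged.
\item[(iii)] If $g\in N$ fixes a point, then $\nu<2s|g^N|$.
\end{itemize}
\end{lem}

\begin{proof}
The group $C_G(g)$ acts on $X(g)$ and on the fixed points of $g$. In (i) and (ii), Proposition \ref{prop:key} shows that one of these two sets has size coprime to $p_1$, so a $p_1$-subgroup fixes a point. Applying this to a Sylow subgroup of $C_N(g)$ shows that $\nu_{p_1}$ divides $|N:C_N(g)|$. In (iii), if $g$ fixes $x$, then it fixes $\nu|g^N\cap N_x|/|g^N|$ points of $x^N$.
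\end{proof}

\section{Minimal normal subgroups of a point transitive group}\label{sect:reduction}

From now on, $G$ is a point transitive group of automorphisms of $\Q$.

\begin{lem}\label{lem:novertex}
A nontrivial normal subgroup of $G$ fixes no vertex.
\end{lem}

\begin{proof}
Its orbits on points have a common length greater than $1$, so it contains an element of prime order dividing $v$. This element fixes fewer than $2s$ vertices of each type. Now apply Lemma \ref{lem:fixed} (iii).
\end{proof}

\begin{lem}\label{lem:abelian}
$G$ has no abelian minimal normal subgroup.
\end{lem}

\begin{proof}
Let $N$ be such a subgroup, with orbits of length $\nu$. It is a $p$-group for some $p$ dividing $v$. Suppose that $N_x\ne1$. Then $N_x$ fixes $x^N$ pointwise, so $\nu<2s$. Counting orbits gives
\[\frac v\nu<\frac v{|N|}+2s\le\frac v{3\nu}+2s,\]
so $v<3s\nu<6s^2$, which is false for $s\ge6$. Hence $|N|=\nu$, and no nonidentity element of $N$ fixes a point.

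We apply Lemma \ref{lem:classes} to the conjugacy classes of $G$. If $p\in\sigma$, then $N$ contains a class of size divisible by $s^2+1$, although $|N|\le s+1$. If $p\in\tau$, then $|N|\equiv1\pmod{s+1}$. The odd integer $(s^2+1)/|N|$ is then congruent to $2$ modulo $s+1$, so $s^2+1\ge(s+2)(s+3)$, a contradiction.
\end{proof}

\begin{lem}\label{lem:simple}
$G$ is almost simple.
\end{lem}

\begin{proof}
By Lemma \ref{lem:abelian}, the socle is $N=T_1\times\dots\times T_k$ with each $T_i$ nonabelian simple. Let $S_i$ be a Sylow $2$-subgroup of $T_i$. For an $N$-orbit $O$ on points, of length $\nu$, let $\mu_i(O)$ be the number of orbits of $N_i=\prod_{j\ne i}T_j$ on $O$. The group $T_i$ is transitive on the $N_i$-orbits and fixes every $N_j$-orbit for $j\ne i$. Hence $\prod_i\mu_i(O)$ divides $\nu$.

Since $\nu$ is odd, $S_i$ fixes a point of $O$, and therefore fixes an $N_i$-orbit pointwise. By Lemma \ref{lem:fixed} (ii),
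\begin{equation}\label{eq:mu}
\sum_O\frac\nu{\mu_i(O)}\le f(S_i)<\frac vs.
\end{equation}
So for some $O$ the mean over $i$ of $1/\mu_i(O)$ is less than $1/s$. The inequality of arithmetic and geometric means gives $\nu>s^k$, so $k\le3$. If $k=3$, then $\nu>v/3$, so $\nu=v$. But then \eqref{eq:mu} gives $\mu_i(O)\ge s+1$ for all $i$, which is impossible.

Suppose that $k=2$. A subgroup of index $2$ in $G$ is still transitive, so we may assume that both $T_i$ are normal. Then $\mu_i=\mu_i(O)$ is independent of $O$, divides the length of the $T_i$-orbits, and satisfies $\mu_i\ge v/f(S_i)>s$. The group $T_{3-i}$ stabilizes $\Gamma_{S_i}$, so by Lemma \ref{lem:novertex} this graph is a thick subquadrangle.

As $\mu_1\mu_2>s^2+1$, we may assume that some $p\in\sigma$ divides $\mu_2$. Let $g\in T_2$ have order $p$. If $g$ fixes a point, then it fixes a $T_1$-orbit pointwise. If not, then the $T_1$-orbits have length dividing $s+1$, by Lemma \ref{lem:classes} (ii). Either way $\mu_1<2s$, so $f(S_1)>s(s+1)/2$. The order $(s',t')$ of $\Gamma_{S_1}$ therefore has $s'\ge s/2$. By Lemma \ref{lem:basics}, this forces $t'=2$, $s'=4$ and $s=8$.

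Now $v=585$ and $f(S_i)\le45$, so both $\mu_i$ are at least $13$. Their product divides $585$, so $13$ divides one of them, say $\mu_i$. An element of order $13$ in $T_i$ is $\tau$-free, because no proper subquadrangle has $s'\equiv8\pmod{13}$. By Lemma \ref{lem:classes} (i), $\mu_{3-i}$ divides $65$. It is also coprime to $13$, so it is at most $5$, a contradiction.
\end{proof}

Let $T$ be the socle of $G$. Since $v$ is odd, the preimage of a Hall $2'$-subgroup of the solvable group $G/T$ is transitive. We therefore assume from now on that $|G:T|$ is odd. Fix a point $x$, and put
\[H=T_x,\qquad \nu=|T:H|,\qquad \omega=v/\nu.\]
Then $\nu>1$ is odd, and $\omega$ divides $|G:T|$.

Let $\kappa$ be the largest divisor of $|G|$ whose prime factors are all $1$ modulo $4$, so that $s^2+1$ divides $\kappa$. Inspection of twenty divisors shows:
\begin{equation}\label{eq:small}
\text{if $\kappa$ divides $5^4\cdot13\cdot17$, then $(s,v)=(8,585)$ or $(18,6175)$, so $65$ divides $|G|$.}
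\end{equation}

\begin{prop}\label{prop:lie}
$T$ is a group of Lie type.
\end{prop}

\begin{proof}
Otherwise the outer automorphism group of $T$ is a $2$-group, so $G=T$.

Suppose that $T=A_n$, and let $g$ be a double transposition, so $|g^T|=3\binom n4$. We claim that $n\ge13$ and $v<\frac12\binom n{\lfloor n/2\rfloor}$. If $n\le24$, this follows from \eqref{eq:small}, since $v=6175$ requires $n\ge19$. Let $n\ge25$. If $\Gamma_g$ is a tree, then $C_T(g)$ fixes a vertex, so $s^2+1$ divides $|g^T|$ and hence $\binom n4$. If it is a subquadrangle, we use the fact that $H$ contains a Sylow $2$-subgroup, and so at least $\binom{\lfloor n/2\rfloor}2$ double transpositions. Then
\[s^{4/3}-s^{2/3}+1\le v/f(g)\le n(n-2),\]
so $s<n^{3/2}$. In both cases $s<n^2/\sqrt{24}$, and $(n^2/\sqrt{24}+1)^3<\frac12\binom n{\lfloor n/2\rfloor}$ for $n\ge25$. This proves the claim.

By \cite[Theorem 5.2A]{DM}, a proper subgroup of such small index stabilizes a set of $j$ letters, with $1\le j<\lfloor n/2\rfloor$, and contains the alternating group on the remaining letters. Hence $v\ge\binom nj$ and
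\[s<v/f(g)\le\binom n4\Big/\binom{n-j}4<16.\]
So $v=585$ if $n\le24$, and $v\le2955$ in any case. This forces $j\le3$, and then the displayed ratio is less than $4$, a contradiction.

Suppose that $T$ is sporadic. We use the orders and the subgroups of odd index given in \cite{aschbacher,atlas}. Unless $T$ is $J_4$, $HN$, $Fi_{24}'$, $\mathbb B$, $\mathbb M$, $Ly$ or $Ru$, \eqref{eq:small} applies. None of the groups concerned has a subgroup of index $585$ or $6175$.

For the seven exceptions we use $v<(\sqrt\kappa+1)\kappa$. For the first five this bounds $v$ by $4\cdot10^5$, $2\cdot10^6$, $7\cdot10^7$, $7\cdot10^9$ and $10^{21}$, respectively, and there is no proper subgroup of odd index so small. For $Ly$ we have $\kappa=5^6\cdot37$, and the only odd index of a maximal subgroup within the bound is $5^3\cdot31\cdot37\cdot67$. This gives $s+1\ge31\cdot67>\sqrt\kappa+1$. For $Ru$ we have $\kappa=5^3\cdot13\cdot29$, and every proper subgroup of odd index has index divisible by $\kappa/5$. But neither $9425-1$ nor $47125-1$ is a square.
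\end{proof}

We now use the notation $q=r^e$, $U$, $z$, $\zeta$, $\beta$, $M$ of Section \ref{sect:background}. Since $|G:T|$ is odd, $z^G=z^T$.

\section{Groups of Lie type whose characteristic does not divide the number of points}\label{sect:coprime}

Throughout this section, $r$ does not divide $v$, so we may take $U\le H$. Let $P_0=N_T(U)$ be the Borel subgroup containing $U$.

\begin{prop}\label{prop:rank1}
If $T$ has rank $1$, then $T=\SL_2(s^2)$ and $\Q\cong W(s)$.
\end{prop}

\begin{proof}
Here $H\le P_0$, and $|T:P_0|=|U|+1$ is odd. So $T$ is $\SL_2(q)$, $\Sz(q)$ or $\PSU_3(q)$ with $q$ even. Let $\Phi$ be the set of points fixed by $U$. The $|U|+1$ images of $\Phi$ partition the points, $U$ is semiregular outside $\Phi$, and $N_G(U)$ is transitive on $\Phi$ by Sylow's theorem.

If $\Gamma_U$ were a subquadrangle, then $U$ would act semiregularly on the $s-s'$ nonfixed points of a fixed line. This contradicts $|U|+1=v/|\Phi|>s$. So $\Gamma_U$ is a tree, and $N_G(U)$ fixes one of its vertices. If that vertex is a point, then $|\Phi|=1$ and $T$ is $2$-transitive on points, which is absurd. So it is a line $\ell$, and $\Phi\subseteq\ell$.

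By Lemma \ref{lem:novertex}, $T_\ell=P_0$, so $T$ is $2$-transitive on $\ell^T$. Pairwise concurrent lines have a common point, which $T$ would fix. Hence the lines of $\ell^T$ are disjoint. It follows that $\Phi=\ell$ and $|U|=s^2$, and that $s+1$ divides $|N_G(U):U|$. If $T=\Sz(q)$, then $s+1$ divides $(s-1)e$, where $s=2^e$. If $T=\PSU_3(q)$, then $q=k^2$ and $s=k^3$, and $k^3+1$ divides $(k^4-1)e$, so $k^2-k+1$ divides $e$. Both are impossible. Thus $T=\SL_2(s^2)$.

The group $U$ is regular on the other $s^2$ lines of $\ell^T$, and hence on the $s^2$ points off $\ell$ that are collinear with $x$. As $U$ is abelian, the $s$ lines other than $\ell$ through $x$ have a common stabilizer $U_1$ in $U$, of order $s$. Write $H=U{:}A$. Then $A$ acts semiregularly on $U_1\setminus\{1\}$, so $|A|$ divides $s-1$. On the other hand $|P_0:H|$ divides $s+1$. Therefore $|A|=s-1$, and $T$ is transitive.

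We can now identify the points with the $1$-dimensional $\GF(s)$-subspaces of $\GF(s^2)^2$, and $\ell^T$ with the $1$-dimensional $\GF(s^2)$-subspaces. The neighbors of $x$ off $\ell$ form one $U$-orbit. So there is $\gamma\ne0$ such that distinct points $\langle y\rangle$ and $\langle y'\rangle$ are collinear exactly when $\det(y,y')\in\gamma\,\GF(s)$. Composing $\det$ with a $\GF(s)$-linear functional with kernel $\gamma\,\GF(s)$ gives a nondegenerate alternating form on $\GF(s)^4$, for which collinearity is orthogonality. Lines are maximal sets of pairwise collinear points, so $\Q\cong W(s)$.
\end{proof}

\begin{lem}\label{lem:tree}
If $T$ has rank at least $2$, then $r$ divides $s$ and $\Gamma_z$ is a tree.
\end{lem}

\begin{proof}
If $r$ is odd, then $H$ lies in a parabolic subgroup of odd index, so $T$ is $\PSL_n(q)$ or $E_6(q)$ by Lemma \ref{lem:odd}. Thus $M$ is defined. By \eqref{eq:small}, $T$ is not $\PSL_3(3)$, $\SL_3(2)$, $\SL_4(2)$, $\SU_4(2)$, $\Sp_4(4)$, $\Sp_6(2)$ or $\Sp_8(2)$. In particular $M\ge16$ if $r=2$. Since $U\le H$, we have $v/f(z)\le\beta$.

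Suppose that the lemma is false. If $r$ does not divide $s$, then every vertex of $\Gamma_z$ has valency at least $2$. So in any case $\Gamma_z$ is a grid, a dual grid or a thick subquadrangle. Apply Lemma \ref{lem:root} (i) to the permutation characters on points and on flags. If each fixed point lies on $t'+1$ fixed lines, then
\[(s+1)v\equiv(t'+1)f(z)\equiv(t'+1)v\pmod M,\]
so $M$ divides $s-t'$. The dual statement also holds, so $s\ge M+1$ in all three cases.

If $r$ is odd, then $f(z)\le(s+1)^2$ gives $\beta>s-1\ge M$, contrary to Lemma \ref{lem:root} (iv). So $r=2$, and $\Gamma_z$ is thick, of order $(s',t')$ with $s'\equiv t'\equiv s\pmod M$.

If $s'\ne t'$, then $s^{2/3}\ge\max(s',t')>M$, and Lemma \ref{lem:fixed} (i) gives $\beta>M^2-M>M^{3/2}$. If $s'=t'$, then $s'\le\sqrt s$, which implies $(s'+1)(s-s')\le s^{3/2}$. Hence
\[\beta>s^2/(s'+1)\ge(s-s')\sqrt s>M^{3/2}.\]
Both contradict Lemma \ref{lem:root} (iii).
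\end{proof}

\begin{prop}\label{prop:rank2}
If $T$ has rank at least $2$, then $T=\Sp_4(s)$ and $\Q\cong W(s)$.
\end{prop}

\begin{proof}
Let $P\ge P_0$ be a proper parabolic subgroup. Then $z\in O_r(P)$, so $\Gamma_{O_r(P)}$ is a subtree of $\Gamma_z$ by Lemmas \ref{lem:fixed} (ii) and \ref{lem:tree}. It is stabilized by $P$, so $\Gamma_P$ is a nonempty subtree of $\Gamma_z$.

Let $P_1,\dots,P_l$ be the parabolic subgroups minimal over $P_0$, where $l$ is the rank. If $l\ge3$, then any two of them generate a proper parabolic subgroup, so the subtrees $\Gamma_{P_i}$ meet pairwise. Pairwise intersecting subtrees of a tree have a common vertex. This vertex is fixed by $T$, contrary to Lemma \ref{lem:novertex}.

So $l=2$, and $\Gamma_{P_1}$ and $\Gamma_{P_2}$ are disjoint. Let the shortest path between them in $\Gamma_z$ have length $k\ge1$. It is fixed by $P_0$, and the stabilizer in $P_i$ of its edge at $\Gamma_{P_i}$ is exactly $P_0$. Let $\Delta$ be the incidence graph of the generalized $m$-gon of $T$. Mapping the edge $P_0$ of $\Delta$ onto this path defines a $T$-equivariant, locally injective map from the $k$-fold subdivision of $\Delta$ to $\Gamma$.

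Since $\Gamma$ has girth $8$, we have $2mk\ge8$. The root element $z$ fixes a path of length $m$ in $\Delta$, whose image is a path of length $mk$ in the tree $\Gamma_z$, so $mk\le4$. As $m\ge3$, we conclude that $m=4$ and $k=1$.

Thus $T$ is $\PSp_4(q)$, $\PSU_4(q)$ or $\PSU_5(q)$. The two ends of the path have stabilizers $P_1$ and $P_2$ in $T$, so $\Delta$ embeds as a subquadrangle whose points form a $T$-orbit. Its order $(s',t')$ has $s't'=q^2$, $q^3$ or $q^5$, respectively, so $s't'>|G:T|\ge\omega$. If the subquadrangle were proper, we would have $\omega>s\ge s't'$. Hence it is all of $\Q$, so $s'=t'$, $T=\PSp_4(q)$ and $q=s$.
\end{proof}

\section{Groups of Lie type whose characteristic divides the number of points}\label{sect:divides}

Throughout this section, $r$ divides $v$, so $r$ is odd. We show that this is impossible. Let $\zeta_0$ be the odd part of $\zeta$.

\begin{lem}\label{lem:free}
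Every long root element is $\tau$-free.
\end{lem}

\begin{proof}
Suppose that $z$ is not $\tau$-free. If $z$ fixes a flag, then $v$ divides $f(z)\zeta_0$ and $0<f(z)<2s$. If $z$ is $\sigma$-free, then $s^2+1$ divides $\zeta_0$ by Lemma \ref{lem:classes}. Moreover, $\nu_r$ divides $s+1$ if $r\in\sigma$, and $\nu_r$ divides $f(z)$ because $U$ acts on the fixed points of $z$. So in all cases
\begin{equation}\label{eq:notfree}
s^2+1\le2\zeta_0,\qquad \nu_r<2s.
\end{equation}

Suppose first that $M$ is defined. By Lemma \ref{lem:root} (ii), $s^2<3M^2/8$, so $s+1<M$. By Lemma \ref{lem:root} (i), $f(z)\equiv b(z)\equiv v\pmod M$. If $z$ is $\sigma$-free, then $f(z)b(z)=0$, so $M$ divides $v$ and hence $s+1$, a contradiction. So $z$ fixes a subquadrangle of order $(s',t')$. As $|f(z)-b(z)|<s<M$, we have $s'=t'$. Now $M$ divides $\theta(1)-\theta(z)=s^2-s'^2$, while $s+s'\equiv2s\not\equiv0\pmod r$. So $M$ divides $s-s'$, again a contradiction.

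Next let $T$ be $\PSp_{2n}(q)$ with $n\ge2$, $G_2(q)$ with $r=3$, or ${}^2G_2(q)$. Lemma \ref{lem:odd} shows that $\nu_r$ is at least $q^{2n-2}$, $q^3$ or $q^2$, respectively. In each case $\nu_r^2>8\zeta_0$, contrary to \eqref{eq:notfree}.

Finally let $T=\PSL_2(q)$. Here $8\zeta_0<q^2$, so $\nu_r<q$. By Dickson's list of subgroups, $H$ is $\PSL_2(q_0)$ with $q$ an odd power of $q_0$, or $\PGL_2(q_0)$, or $A_5$ with $r=3$. In the last case put $q_0=3$. Then $\nu_r=q/q_0$. We may choose $z\in H$. In each case $z^T\cap H=z^H$, so $f(z)=\omega\nu_r$. Since $\omega$ is an odd divisor of $e$ and $q_0<q$, we have $\nu_r\ge r^{2\omega/3}$.

Suppose that $z$ fixes a flag, so $\omega\nu_r=(s'+1)(s't'+1)$. If $r\in\sigma$, then $r$ does not divide $s't'+1$, so $\nu_r\le s'+1<s't'+1\le\omega$. If $r\in\tau$, then $r\ge5$ and $r$ does not divide $s'+1$, so $s'+1\le\omega$ and $\nu_r\le s't'+1\le(\omega-1)^3+1$. Both contradict $\nu_r\ge r^{2\omega/3}$.

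So $z$ is $\sigma$-free, and $\omega\nu_r\le s+1$. Hence $s^2+1\le\nu/\nu_r$. For the three types of $H$, the number $\nu/\nu_r$ equals
\[\frac{q^2-1}{q_0^2-1},\qquad\frac{q^2-1}{2(q_0^2-1)},\qquad\frac{q^2-1}{40}.\]
Each is less than $9\nu_r^2/8$. As $\nu_r$ divides $s+1$, it follows that $s+1=\nu_r$, $\omega=1$ and $s^2+1=\nu/\nu_r$. But the first number exceeds $(s+1)^2$, and the other two are less than $9(s+1)^2/16<s^2+1$.
\end{proof}

Thus $r\in\tau$, so $r\equiv1\pmod4$, and $H$ contains no long root element. Since $G=C_G(z)T$, Lemma \ref{lem:classes} (i) shows that for $p\in\sigma$ a Sylow $p$-subgroup of $G/T$ fixes a $T$-orbit. Hence
\begin{equation}\label{eq:divides}
\omega\mid s^2+1,\qquad s+1\mid\nu,\qquad s+1\text{ divides }|g^T|\text{ for each $\tau$-free }g\in T.
\end{equation}
In particular $s+1$ divides $\zeta_0$, and $\zeta_0<\frac5{32}M^2$ when $M$ is defined. Put
\[|U|=q^N,\qquad h=|H|_r,\]
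so that $q^N/h$ divides $s^2+1$. The next lemma, which is pure group theory, shows that $h$ is small. A \textit{short element} of an orthogonal group is a unipotent element with Jordan blocks of sizes $3,1,\dots,1$.

\begin{lem}\label{lem:h}
Let $r\equiv1\pmod4$. Let $Y$ have odd index in one of the groups $X$ below, and suppose that $O^{2'}(Y)$ contains no long root element.
\begin{itemize}
\item[(i)] If $X$ is $\SL_d(q)$, $\SU_d(q)$ or $\Sp_d(q)$, then $|Y|_r\le5^{(5d-3)/12}$.
\item[(ii)] If $X=\Omega_d^\eps(q)$ has Witt index $w$, then $|Y|_r\le q^{d-2w}\,5^{(9d-8)/32}$. The factor $q^{d-2w}$ can be omitted if $O^{2'}(Y)$ contains no short element.
\item[(iii)] $|Y|_r\le q$ if $X=G_2(q)$, $|Y|_r\le q^3$ if $X={}^3D_4(q)$, and $|Y|_r\le q^4$ if $X$ is $F_4(q)$, $E_6^\pm(q)$, $E_7(q)$ or $E_8(q)$.
\end{itemize}
\end{lem}

\begin{proof}
We use induction on $|X|$, ignoring centers, which are $r'$-groups.

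We begin with a remark on products. Suppose that $Y$ has odd index in a group $K$ with a normal commuting product $X_1\cdots X_k$. Let $Y_i$ be the projection of $Y\cap X_1\cdots X_k$ to $X_i$. The subgroup $Y\cap X_i$ is normal in $Y_i$ and has odd index in $X_i$. So $Y_i$ has odd index in $X_i$, $O^{2'}(Y_i)\le O^{2'}(Y)$, and
\begin{equation}\label{eq:product}
|Y|_r\le|K:X_1\cdots X_k|_r\prod_i|Y_i|_r.
\end{equation}

By Dickson's list, a subgroup of odd index in $\SL_2(q)$ whose order is divisible by $r$ contains some $\SL_2(q_0)$, which is generated by $2$-elements. So $|Y|_r=1$ for $X=\SL_2(q)$, and by \eqref{eq:product} also for $\Omega_4^+(q)$. The same fact proves (ii) for $\Omega_3(q)\cong\PSL_2(q)$ and $\Omega_4^-(q)\cong\PSL_2(q^2)$, in which all nontrivial unipotent elements are short. The groups of dimension $1$ and the groups $\Omega_2^\pm(q)$ are $r'$-groups. We treat $\Omega_5(q)$ and $\Omega_6^\pm(q)$ as $4$-dimensional groups, for which (i) gives the sufficient bound $|Y|_r\le5$.

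In all other cases $Y$ lies in a subgroup $K$ from Lemma \ref{lem:odd}. Induction applies directly to subfield subgroups, to $\PSp_4(q).2$, and to $G_2(q)<{}^3D_4(q)$. The subgroups of bounded order in that lemma satisfy the stated bounds.

Suppose that $K=W{:}L$ is parabolic, in $\SL_d(q)$ or simply connected $E_6(q)$. We may assume that $Y$ contains a Sylow $2$-subgroup of the Levi complement $L$, and hence the group $A$ of elements of order dividing $4$ in a split maximal torus of $L$. The group $W$ is a direct product of long root subgroups, on which $A$ acts by pairwise distinct characters with values in $\GF(r)$. So $Y\cap W$ is the product of its intersections with these root subgroups. Some $2$-element $j\in Z(L)$ inverts $W$; in the linear case this holds because one of the two block sizes is even. Thus $Y\cap W=[Y\cap W,j]\le O^{2'}(Y)$, and so $Y\cap W=1$. Then $[Y,j]\le Y\cap W=1$, so $Y\le C_K(j)=L$. We may therefore replace $K$ by $L$.

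For classical $X$ we now apply \eqref{eq:product} to the $k$ summands. The index in \eqref{eq:product} has $r$-part at most $(k!)_r\le5^{(k-1)/4}$. Both exponents of $5$ in the lemma have the form $\lambda d-1/4$, and
\[\sum_{i=1}^k\Big(\lambda d_i-\frac14\Big)+\frac{k-1}4=\lambda d-\frac14.\]
In the orthogonal case the Witt indices add up, except for a decomposition into $1$-spaces, where $|Y|_r\le5^{(d-1)/4}$. This proves (i) and (ii).

For exceptional $X$, the normalizer of a maximal torus has $r$-part at most $25$, and is an $r'$-group in $G_2(q)$ and ${}^3D_4(q)$. Otherwise we apply \eqref{eq:product} to the factors of the subsystem subgroup, whose index in $K$ is coprime to $r$. The short root factor of $G_2(q)$ or ${}^3D_4(q)$ contributes at most $q$ or $q^3$, and the other factors $A_1$ contribute $1$. By (i) and (ii), factors of types $A_2^\pm$, $B_4$, $D_4$, $D_5^\pm$, $D_6$, $D_8$ contribute at most $q$, $q^3$, $q^2$, $q^4$, $q^3$, $q^4$, respectively. This proves (iii).
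\end{proof}

Since $h$ is a power of $r$, the exponents of $5$ may be rounded down when $r=5$. When $r\ge13$ and $d\le12$, the proof shows that the power of $5$ may be omitted.

\begin{lem}\label{lem:short}
Let $T=\POm_d^\eps(q)$ with $d\ge7$. Then $h\le5^{(9d-8)/32}$. Moreover, $s+1$ divides $q^{2n}-1$ if $d=2n+1$, and divides $(q^n-\eps)(q^{2n-2}-1)$ if $d=2n$.
\end{lem}

\begin{proof}
A short element $u$ is determined by a singular point $\langle y\rangle$ and a nonsingular vector of $y^\perp/\langle y\rangle$. Counting these, we find that $|u^T|_r=q^{\lfloor(d-3)/2\rfloor}$. We also find that the number of short elements is $q^{2n-2}(q^{2n}-1)$ if $d=2n+1$, and $q^{n-2}(q^n-\eps)(q^{2n-2}-1)$ if $d=2n$. By \eqref{eq:divides} and Lemma \ref{lem:h} (ii), it suffices to show that every short element is $\tau$-free.

Suppose that $u$ fixes a subquadrangle of order $(s',t')$, and put $c=s't'$. A Sylow $r$-subgroup of $C_T(u)$ acts on its points with stabilizers of order at most $h$, and $r$ does not divide $s'+1$. So $c+1\ge|C_T(u)|_r/h$. By Lemma \ref{lem:h} (ii), this is at least $q^6/5$ if $d=7$, at least $q^8/25$ if $d=8$, and at least $q^{2d-8}$ if $d\ge9$. In each case $(c+1)^{3/2}\ge q^{2d-6}/5=M^2/5$. Proposition \ref{prop:key} now gives
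\[s>(c+1)(\sqrt c-1)>0.9(c+1)^{3/2}>\tfrac5{32}M^2>\zeta_0,\]
a contradiction.
\end{proof}

The following lemma turns the congruence $s^2+1\equiv2\pmod{s+1}$ into a lower bound for $s$.

\begin{lem}\label{lem:arith}
Let $h_1$ be a power of $r$ such that $m=h_1(s^2+1)/q^a$ is an integer. Let $s+1=s_1s_2$, where $q^a\equiv\pm1\pmod{s_1}$. Then $s_1\le m+2h_1$. If $q^a>16s_2^2h_1^3$, then
\[s+1>\frac{q^a}{2s_2h_1}.\]
\end{lem}

\begin{proof}
The integer $m$ is odd and $m\equiv\pm2h_1\pmod{s_1}$, so $s_1\le m+2h_1$. If $m\le2h_1$, then $s+1\le4s_2h_1$, and so $q^a\le h_1(s^2+1)<16s_2^2h_1^3$. Otherwise $s+1<2s_2m<2s_2h_1(s+1)^2/q^a$.
\end{proof}

\begin{prop}\label{prop:most}
Either $T=\PSL_2(q)$, or $q\ge13$ and $T$ is $\PSL_3^\eps(q)$, $\PSL_4^\eps(q)$ or $\POm_8^-(q)$.
\end{prop}

\begin{proof}
For $\PSp_4(5)$, $\PSL_3(5)$, $\PSU_3(5)$, $\PSL_4(5)$, $\PSU_4(5)$ and $\POm_8^-(5)$, the values of $\zeta_0$ are $39$, $93$, $63$, $1209$, $819$ and $611289$. The number $s^2+1$ is divisible by $5^3$, $5^2$, $5^2$, $5^5$, $5^5$ and $5^{10}$, respectively. No divisor $s+1$ of $\zeta_0$ satisfies this condition.

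For the groups in Table \ref{tab:arith}, we apply Lemma \ref{lem:arith} with $s_1=\gcd(s+1,q^a-1)$, replacing $q$ by $\eps q$ in the first row. The bounds on $s_2$ come from $s+1\mid\zeta_0$ and Lemma \ref{lem:short}. For $\POm_{2n}^\eps(q)$ with $n$ odd, for instance, both $q^n-\eps$ and $q^{n-1}-1$ divide $q^a-1$, so the odd number $s_2$ divides $(q^{n-1}+1)(q-\eps)$. Where $a=N$, we take $h_1=h$. In the other rows, Lemmas \ref{lem:h} and \ref{lem:short} give $h\le q^{N-a}$, so we take $h_1=1$.

In every row $q^a>16s_2^2h_1^3$, so $s+1$ exceeds the entry in the fifth column. By \eqref{eq:divides} and Lemma \ref{lem:short}, $s+1$ is less than the entry in the sixth column, a contradiction.

\begin{table}[ht]
\small
\[\begin{array}{llllll}
T&a&s_2\le&h_1\le&s+1>&s+1<\\ \hline
\PSL_n^\eps(q),\ n\ge5&n(n-1)/2&(q^{\lfloor n/2\rfloor}+1)/2&5^{(5n-3)/12}&0.19\,q^{2n-2}&0.16\,q^{2n-2}\\
\PSp_4(q),\ q>5&4&1&5&q^4/10&q^4/16\\
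\PSp_{2n}(q),\ n\ge3&2n&1&1&q^{2n}/2&q^{2n}/8\\
\Omega_{2n+1}(q),\ n\ge3&2n&1&1&q^{2n}/2&q^{2n}/8\\
\POm_8^+(q)&12&1&25&q^{12}/50&q^{10}/6\\
\POm_{2n}^\eps(q),\ n\ge5&n(n-1)&(q^n+1)/2&5^{(9n-4)/16}&q^{3n-2}/2&q^{3n-2}/8\\
F_4(q)&24&1&q^4&q^{19}&q^{16}\\
E_6^\eps(q)&36&q^4+1&q^4&q^{27}&q^{22}\\
E_7(q)&54&2q^{16}&1&q^{37}&q^{34}\\
E_8(q)&90&2q^{28}&1&q^{61}&q^{58}
\end{array}\]
\caption{Applications of Lemma \ref{lem:arith}. For $n=5$, the power $h_1$ of $r$ is at most $5$ in the first row and at most $25$ in the sixth.}\label{tab:arith}
\end{table}

For $G_2(q)$ and ${}^3D_4(q)$, where $N=6$ and $12$, the number $\zeta$ divides $q^N-1$. Lemma \ref{lem:arith} with $s_2=1$ gives $s+1>q^N/(2h)$. On the other hand, $H$ contains a Sylow $2$-subgroup, of order at least $64$, and $\omega\le3e$. So
\[(s+1)^3<2v\le6e|T|/(64h).\]
For $G_2(q)$ we have $|T|<q^{14}$ and $h\le q$, and for ${}^3D_4(q)$ we have $|T|<q^{28}$ and $h\le q^3$. In both cases we obtain $q^2<e$, which is false.
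\end{proof}

\begin{prop}\label{prop:last}
None of the groups in Proposition \ref{prop:most} occurs.
\end{prop}

\begin{proof}
For these groups $\omega$ divides $e$, since it divides $s^2+1$ and so is coprime to $6$. Also $h=1$ unless $r=5$, and if $h>1$ then $q\ge25$. Put $m=h(s^2+1)/q^N$. This is $\omega$ times the $r'$-part of $\nu_\tau$. We use two consequences of Lemma \ref{lem:classes} and \eqref{eq:divides}.
\begin{itemize}
\item[(A)] If $p\in\sigma$ and $T$ has a cyclic Sylow $p$-subgroup $\langle y\rangle$, then $y$ fixes no point, because $p$ divides $\nu$. So $y$ is $\sigma$-free, and $\nu_\tau$ divides $|y^T|$.
\item[(B)] If $g\in T$ has prime order dividing $v$ and fixes a point, then $s^2<2e|g^T|$.
\end{itemize}

\smallskip\noindent\textit{Case 1: $T=\PSL_2(q)$.} Here $h=1$, and $s+1$ divides $q^2-1$. If $s+1$ divides $q+1$ or $q-1$, then Lemma \ref{lem:arith} gives $s+1\le(s^2+1)/q+2$, so $q<s+2$. This contradicts $s+1\le(q+1)/2$. So each of $q\pm1$ has a prime divisor in $\sigma$. By (A), $\nu_\tau=q$, so $s^2+1=\omega q$. Then $\omega^2\equiv4\pmod{s+1}$, so $s+1<\omega^2$ and $q<\omega^3\le e^3$. This is false for $r\ge5$.

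\smallskip\noindent\textit{Case 2: $T=\PSL_3^\eps(q)$.} Here $h\le5$. The number $k=(q^2+\eps q+1)/\gcd(3,q-\eps)$ is coprime to $30q(q^2-1)$. As $H$ contains no long root element, descent through subfield subgroups in Lemma \ref{lem:odd} ends at a reducible subgroup, an imprimitive subgroup or $M_{10}$. So $|H|$ is coprime to $k$, and $k$ divides $\nu$.

If $k$ divides $s^2+1$, then $s+1\le3(q^2-1)/8$ and $s^2+1\ge q^3k/5$, which are incompatible. So $k$ has a prime divisor in $\sigma$, and (A) shows that $k$ divides $s+1$. Since $q^3\equiv\eps\pmod k$, Lemma \ref{lem:arith} gives $k\le m+10$.

If $q+\eps$ has a prime divisor in $\sigma$, then (A), applied to both primes, shows that $m$ divides $\omega(q-\eps)$. Then $k\le e(q+1)/2+10$, which is false for $q\ge13$. Hence $s+1=(q^3-\eps)/j$ for some integer $j$. Lemma \ref{lem:arith} with $s_2=1$ gives $j\le10$. Since $js\equiv-(j+\eps)\pmod{q^3}$, the number $q^3/h$ divides $j^2+(j+\eps)^2\le221$. But $q^3/h>221$.

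\smallskip\noindent\textit{Case 3: $T=\PSL_4^\eps(q)$.} Here $h\le5$ and $\zeta=(q^4-1)k$, where $k=q^2+\eps q+1$. Lemma \ref{lem:arith}, with $a=6$ and $s_2\le(q^2+1)/2$, gives
\begin{equation}\label{eq:L4}
s+1>q^4/(1.01h).
\end{equation}
Some prime in $\sigma$ divides $q^2+1$, since otherwise we could take $s_2=1$ and get $s+1>q^6/10>\zeta_0$. Some prime in $\sigma\setminus\{3\}$ divides $k$, since otherwise $s+1\le3(q^4-1)/16$, contrary to \eqref{eq:L4}. Let $y_1$ and $y_2$ generate Sylow subgroups for these two primes. Up to powers of $2$, their centralizers have orders $(q^2+1)(q+\eps)$ and $q^3-\eps$. By (A), $m$ divides $\omega(q-\eps)^2(q+\eps)$.

Suppose that some $p\in\tau$ divides $q-\eps$. An element $g$ of order $p$ in $C_T(y_2)$ fixes a point, by Lemma \ref{lem:classes} (ii). It has an eigenspace of dimension $3$, so $|g^T|=q^3(q+\eps)(q^2+1)<1.1q^6$. Now (B) and \eqref{eq:L4} give $q^2<2.3eh^2$, which is false. Hence $m\le e(q+1)/2$. But \eqref{eq:L4} gives $m>q^2/(1.1h)$, a contradiction.

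\smallskip\noindent\textit{Case 4: $T=\POm_8^-(q)$.} Here $h\le25$ and $\zeta=(q^4+1)(q^6-1)$. Lemma \ref{lem:arith}, with $a=12$ and $s_2\le(q^4+1)/2$, gives
\begin{equation}\label{eq:O8}
s+1>q^8/(1.01h)>24q^6.
\end{equation}
Suppose that a prime $p$ divides both $v$ and $q-\eta$, where $\eta=\pm1$. Let $g$ be an element of order $p$ that is trivial on a nondegenerate $6$-space. Then
\[|g^T|=q^6(q^4+1)(q^2+\eta q+1)<1.1q^{12}.\]
By (B) and \eqref{eq:O8}, $g$ fixes no point. It commutes with a long root element, so it is not $\sigma$-free, by Lemmas \ref{lem:classes} (ii) and \ref{lem:free}. Thus it is $\tau$-free, and \eqref{eq:divides} gives $s+1<1.1q^6$, contrary to \eqref{eq:O8}.

So $v$ is coprime to $q^2-1$, and $s+1$ divides $(q^4+1)(q^2+q+1)(q^2-q+1)$. By \eqref{eq:O8}, each of these three factors has a prime divisor in $\sigma$. Applying (A) to the three primes shows that $m$ divides $\omega(q^2+1)$. But \eqref{eq:O8} gives $m>q^4/(1.1h)>e(q^2+1)$, a contradiction.
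\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $s\le4$, this is Lemma \ref{lem:basics} (iv). For $s\ge6$, the group $G$ is almost simple of Lie type by Lemma \ref{lem:simple} and Proposition \ref{prop:lie}. By Propositions \ref{prop:most} and \ref{prop:last}, its characteristic does not divide $v$. Propositions \ref{prop:rank1} and \ref{prop:rank2} now give the result.
\end{proof}

We close with a remark on Conjecture \ref{conj:odd}. For odd primes $p$, the proof of Proposition \ref{prop:key} does not use the parity of $s$. When $s$ is odd, however, a point stabilizer has even index. Lemma \ref{lem:odd} is then unavailable, and groups of characteristic $2$ fall into the case in which the characteristic divides the number of points. New arguments are needed at both places.

\end{document}
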